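# Analytic Regularity and Classification of Weak Limits of Willmore Immersions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, in every codimension, which branched Willmore discs are weak limits of Willmore immersions. The only obstructions are the monodromy of a family of flat connections and, in $\mathbb R^3$, the parity of the multiplicity. We also show that a suitable lift of any such sequence to the light cone converges real-analytically through the concentration point. Hence every weak limit is a quotient of real-analytic maps, the energy lost is $4\pi\ell$ with $\ell$ an integer, and the convergence is smooth when $\ell=0$. In $\mathbb R^3$, the second residue $r$ at a point of multiplicity $\theta$ obeys the optimal bound $2r\le\theta+\ell$, and the bubbles are exactly the Möbius images of the flux-free minimal spheres with odd multiplicities.

**Contents**

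1. Introduction
2. The holomorphic curve of a Willmore immersion
3. The analytic lift
4. Regularity of weak limits
5. Removability of the puncture
6. Desingularisation of branch points
7. Classification of bubbles

## 1 Introduction

This paper gives a necessary and sufficient condition for a branch point of a Willmore surface to be produced by bubbling, and describes the convergence at such a point.

Let $n\ge3$ and $W(\Phi)=\int|H|^2d\mathrm{vol}$, where $H$ is half the trace of the second fundamental form $\mathbb I$. By Rivière [23], an immersion into $\mathbb R^n$ is Willmore if and only if
$$d*J=0,\qquad J=\nabla^\perp H+(H\cdot\mathring{\mathbb I})^\sharp .\tag{1.1}$$
Here the last term is regarded as a tangent-valued $1$-form.

A *branched Willmore disc* is a continuous map $\Phi:\overline{\mathbb D}\to\mathbb R^n$ which is a conformal Willmore immersion off $0$, with finite area and $\mathbb I\in L^2$. It has a multiplicity $\theta\ge1$, a first residue $\gamma=\oint *J$ and a second residue $0\le r\le\theta-1$ (see [1]). If $r\ge1$, then $H$ has leading term $\mathrm{Re}(Cz^{-r})$ with $C\in\mathbb C^n\setminus\{0\}$.

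We call $\Phi$ a *weak limit* if, after restricting to a smaller disc and rescaling the variable, there are conformal Willmore immersions $\Phi_k:\overline{\mathbb D}\to\mathbb R^n$ and a real number $\ell\ge0$ such that
$$\Phi_k\to\Phi\ \text{ in }C^\infty_{\rm loc}(\overline{\mathbb D}\setminus\{0\}),\qquad |H_k|^2d\mathrm{vol}_k\rightharpoonup|H|^2d\mathrm{vol}+4\pi\ell\,\delta_0 .\tag{1.2}$$
This is the situation at each concentration point in the bubble tree theorem of Bernard and Rivière [2].

**Theorem A.** *Assume (1.2), and let $f_k(z)=\frac1{2\pi}\int_{\mathbb D}\log|z-\zeta|\,|H_k|^2d\mathrm{vol}_k(\zeta)$. There are holomorphic maps $\Psi_k:\mathbb D\times\mathbb D\to\mathbb C^{n+2}$ with*
$$\Psi_k(z,\bar z)=e^{f_k}\left(1,\Phi_k,\tfrac12|\Phi_k|^2\right),$$
*and they converge locally uniformly on the whole bidisc. Moreover:*

1. *$\ell$ is an integer, and $\Phi=P/Q$ with $P,Q$ real-analytic on $\mathbb D$ and $Q\sim|z|^{2\ell}$ at $0$.*
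2. *If less than $4\pi$ of energy is lost, then $\Phi$ is real-analytic and $\Phi_k\to\Phi$ in $C^\infty_{\rm loc}(\mathbb D)$.*
3. *If $r\ge1$ and $C\cdot C\ne0$, then $2r\le\theta+\ell$. For $n=3$ this inequality always holds.*

Statement (2) allows the second fundamental form to concentrate, with any number of bubbles.

Equation (1.1) is equivalent to the flatness of an explicit family of connections $\alpha_\mu$, $\mu\in\mathbb C^*$, given in (2.3). We say that the *monodromy is trivial* if all of them have trivial holonomy on the complement of the branch points.

**Theorem B.** *A branched Willmore disc in $\mathbb R^n$ is a weak limit if and only if its monodromy is trivial and, in the case $n=3$, its multiplicity is odd.*

In codimension one, the two classical residues decide whether the limit can be reached without loss of energy.

**Theorem C.**

1. *If $\gamma=0$ and $2r<\theta$, then $\Phi$ is real-analytic. If in addition $n\ge4$ or $\theta$ is odd, then $\Phi$ is a weak limit with $\ell=0$.*
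2. *A branched Willmore disc in $\mathbb R^3$ is a weak limit with $\ell=0$ if and only if $\gamma=0$, $\theta$ is odd and $r\le(\theta-1)/2$.*
3. *For every odd $\theta$ and every $r$ with $\theta/2<r<\theta$, there is a sequence (1.2) in $\mathbb R^3$ with $2r=\theta+\ell$.*

A branched Willmore sphere $\Phi:\mathbb C\cup\{\infty\}\to\mathbb R^n$ is a *bubble* if it is the smooth limit, off a finite set, of conformal Willmore immersions of discs $\{|z|<R_k\}$ with $R_k\to\infty$ and bounded energy. Up to Möbius transformations, this covers all the spheres in the bubble trees of [2].

**Theorem D.**

1. *Every bubble in $\mathbb R^n$ is a rational function of $(z,\bar z)$, and its energy lies in $4\pi\mathbb N$.*
2. *For $n\ge4$, a branched Willmore sphere is a bubble if and only if its monodromy is trivial.*
3. *For $n=3$, it is a bubble if and only if all its multiplicities are odd and it is a Möbius image of a minimal surface $\mathrm{Re}\,\Gamma$, where $\Gamma$ is a rational null curve in $\mathbb C^3$. In that case it is a limit, off a finite set, of Willmore immersions of the closed sphere with bounded energy.*

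Michelat and Rivière [21, Figure 1] tabulate the twelve families of non-planar minimal surfaces of total curvature greater than $-12\pi$. Seven of them have flux. By Theorem D, the other five all occur as bubbles of Willmore spheres.

| Minimal surface | $(\theta,r)$ at the multiple end | Energy lost at that point |
|---|---|---|
| Enneper | $(3,2)$ | at least $4\pi$ |
| López I | $(5,4)$ | at least $12\pi$ |
| López II | $(5,3)$ | at least $4\pi$ |
| López VIII and IX | $(3,1)$ | none is needed locally |

**Remarks.**

(1) Expansions at branch points are due to Kuwert–Schätzle [13] and Bernard–Rivière [1]. The latter prove smoothness when both residues vanish. Michelat and Rivière state the bound $r\le\theta-2$ for limits of Willmore immersions in [20], and for min-max spheres in [21]. Marque [16] showed that Enneper's surface is a bubble of Willmore spheres, so the first statement needs a hypothesis. He also bounded the second residue when a single minimal bubble forms (see also [17]). Theorems A and C identify the loss $\ell$ as the quantity that governs the bound.

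(2) Conformal minimality of branched Willmore spheres for $n=3,4$ has been studied, after Bryant [3], in [14, 19, 18]. That bubbles in $\mathbb R^3$ are conformally minimal and flux-free is already in [19]. Theorem D (3) adds the parity condition and the converse. See [15] for a survey.

(3) Loop groups were introduced for Willmore surfaces by Hélein [11], and developed in [6, 9]. The family (2.3) is a version of theirs. Treating a harmonic map as a holomorphic curve of subspaces goes back to [27, 24, 8]. The lift $\Psi$ is a fermionic tau function in the sense of [7]. The use of the complex Möbius group in Section 7 follows Bryant [4].

(4) Our proofs use the exact Willmore equation on discs. They do not apply to the viscous approximations of [21], nor to spheres that form in degenerating collars.

## 2 The holomorphic curve of a Willmore immersion

Let $N=n+2$ and $\mathbb C^N=\mathbb Ce_0\oplus\mathbb C^n\oplus\mathbb Ce_\infty$. Extend the bilinear dot product to a form $\langle\,,\rangle$ for which $e_0,e_\infty$ are null, orthogonal to $\mathbb C^n$, and $\langle e_0,e_\infty\rangle=-1$. Put $(p\wedge q)v=\langle p,v\rangle q-\langle q,v\rangle p$ and
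$$T(x)=x\wedge e_\infty,\qquad K(x)=x\wedge e_0,\qquad\Lambda=\mathrm{diag}(-1,0,\dots,0,1).$$
Then $\mathfrak{so}_N=T(\mathbb C^n)\oplus(\mathfrak{so}_n\oplus\mathbb C\Lambda)\oplus K(\mathbb C^n)$, and
$$[\Lambda,T(x)]=T(x),\quad[\Lambda,K(x)]=-K(x),\quad[T(x),K(y)]=y\wedge x+(x\cdot y)\Lambda .\tag{2.1}$$

Let $\Phi$ be a conformal immersion with metric $e^{2\lambda}|dz|^2$, and let $\psi=e_0+\Phi+\frac12|\Phi|^2e_\infty$. For a normal field $h$, the frame $F=e^{T(\Phi)}e^{K(h)}$ satisfies $Fe_0=\psi$ and
$$F^{-1}dF=T(d\Phi)+h\wedge d\Phi+K\left(dh+\tfrac12|h|^2d\Phi\right).\tag{2.2}$$
With the convention $*dz=-i\,dz$, define $\Omega=H\wedge d\Phi$ and
$$\alpha_\mu=T(\mu^{-1}\partial\Phi+\bar\partial\Phi)+\Omega+K(\beta+\mu\bar\beta),\qquad\beta=\tfrac12\left(dH+i*J+|H|^2\bar\partial\Phi\right).\tag{2.3}$$
Explicitly, $\beta(\partial_z)=\nabla^\perp_zH-\frac12|H|^2\Phi_z$ and $\beta(\partial_{\bar z})=-(H\cdot\mathring{\mathbb I})^\sharp(\partial_{\bar z})$. Thus $\beta$ is the unique form such that
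$$\beta+\bar\beta=dH+\tfrac12|H|^2d\Phi,\qquad\beta(\partial_z)\cdot\Phi_z=0,\qquad\beta(\partial_{\bar z})\in\mathbb C\Phi_z .\tag{2.4}$$

**Lemma 2.1.** *We have $d\alpha_\mu+\alpha_\mu\wedge\alpha_\mu=\frac i2(1-\mu)K(d*J)$.*

*Proof.* Write $d^\Omega=d+\Omega$. Since $\Phi_{z\bar z}=|\Phi_z|^2H$, we have $d^\Omega\partial\Phi=0$, so the $T$-component of the curvature vanishes. By (2.1) and (2.4), the middle component has no terms in $\mu^{\pm1}$. By (2.2), the whole curvature vanishes at $\mu=1$. Hence only $K\big(\frac12(1-\mu)d^\Omega(\beta-\bar\beta)\big)$ remains.

Now $\beta-\bar\beta=i*(J-\frac12|H|^2d\Phi)$. In an orthonormal tangent frame $(e_j)$,
$$\sum_j\Omega(e_j)\left(J(e_j)-\tfrac12|H|^2e_j\right)=\tfrac12\nabla|H|^2+|H|^2H=\tfrac12\,\mathrm{div}(|H|^2d\Phi).$$
Therefore $d^\Omega(\beta-\bar\beta)=i\,d*J$. ∎

Let $G$ be the Banach Lie group of loops $g=\sum g_j\mu^j:S^1\to SO_N(\mathbb C)$ with $\sum2^{|j|}|g_j|<\infty$. Let $G_+$ consist of the loops that extend holomorphically to $|\mu|<1$. Let $G_-$ consist of those that extend to $|\mu|>1$ with value $I$ at $\infty$. Since $\mathfrak g=\mathfrak g_-\oplus\mathfrak g_+$, loops near $I$ factor holomorphically as $g_-g_+$.

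Write $\mathcal H=L^2(S^1,\mathbb C^N)=\mathcal H_+\oplus\mathcal H_-$, where $\mathcal H_+$ is spanned by the powers $\mu^j$, $j\ge0$, and let $\pi_\pm$ be the projections. Let $b(v,v')$ be the coefficient of $\mu^{-1}$ in $\langle v,v'\rangle$. For $X\in G$, the subspace $V=X\mathcal H_+$ is *Lagrangian*, that is, equal to its $b$-orthogonal. We call $X$ a *frame* of $V$. It is unique up to right multiplication by $G_+$.

Define an antilinear involution of $\mathcal H$ by
$$\sigma v=\mu^{-1}\delta\,\bar v,\qquad\delta=\mathrm{diag}(\mu,1,\dots,1,\mu^{-1}).$$
It satisfies $b(\sigma v,\sigma v')=\overline{b(v,v')}$, and at $\mu=1$ it is complex conjugation. A loop $g$ is *real* if it equals $g^\sigma=\delta\bar g\delta^{-1}$. On $\mathfrak g$, this operation sends $\mu^jT(x)$ to $\mu^{-j-1}T(\bar x)$ and $\mu^jK(x)$ to $\mu^{1-j}K(\bar x)$, and it conjugates the middle component.

It follows that $\alpha_\mu$ is real and that $\mathfrak g=\mathfrak g_++\mathfrak g_+^\sigma$. By the implicit function theorem,
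$$\text{loops near }I\text{ factor smoothly as (a real loop)}\cdot(\text{an element of }G_+).\tag{2.5}$$

**Definition 2.2.** A family $V(z)$ is *holomorphic* if it has local holomorphic frames. It is a *Willmore curve* if moreover a smooth frame $F$ satisfies
$$F^{-1}\partial_zF=\mu^{-1}\nu+\xi,\qquad\xi\in\mathfrak g_+,\qquad\nu=p\wedge q\neq0,\qquad\langle\partial_zp+\xi|_{\mu=0}\,p,\,q\rangle=0,\tag{2.6}$$
where $p,q$ span an isotropic plane $\Pi$.

This does not depend on the frame. Indeed, a change of frame acts on $\partial_z+\xi|_{\mu=0}$ by a gauge transformation and by adding a term $[\nu,Z]$, and $\langle[\nu,Z]p,q\rangle=0$.

An *extended frame* of $\Phi$ is a real $G$-valued map $F$ with $F^{-1}dF=\alpha_\mu$ and $F|_{\mu=1}=e^{T(\Phi)}e^{K(H)}$. If $\Phi$ is Willmore with trivial monodromy, we obtain one by prescribing at a base point the real loop
$$F=e^{\frac12(1+\mu^{-1})T(\Phi)}\,e^{\frac12(1+\mu)K(H)}.\tag{2.7}$$

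**Lemma 2.3.**

1. *If $F$ is an extended frame, then $V=F\mathcal H_+$ is a Willmore curve.*
2. *Let $V$ be a Willmore curve with a smooth real frame $F$. Suppose that $F|_{\mu=1}e_0$ is proportional to $e_0+\Phi+\frac12|\Phi|^2e_\infty$, with $\Phi_z\ne0$. Then $\Phi$ is a conformal Willmore immersion, and $V$ is locally framed by an extended frame of $\Phi$.*

*Proof.* (1) Near $z_0$, factor $F(z_0)^{-1}F=X_-g_+$. As $\alpha_\mu(\partial_{\bar z})\in\mathfrak g_+$, we get $X_-^{-1}\partial_{\bar z}X_-\in\mathfrak g_-\cap\mathfrak g_+=0$. So $F(z_0)X_-$ is a holomorphic frame. For the frame $F$ we have $\nu=\Phi_z\wedge e_\infty$, and the last condition in (2.6) reads $\beta(\partial_z)\cdot\Phi_z=0$.

(2) Let $\alpha=F^{-1}dF$. Then $\alpha(\partial_{\bar z})\in\mathfrak g_+$, so $\alpha(\partial_z)\in\mathfrak g_+^\sigma\cap(\mu^{-1}\nu+\mathfrak g_+)$. Its $T$-component is thus $\mu^{-1}T(e)$, and $e\ne0$ because $\Phi_z\ne0$.

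Hence $\Pi$ is not orthogonal to $e_0$, and it contains a vector $e^{K(a)}e_\infty$ with $a$ smooth. Multiply $F$ on the right by the real loop $e^{K(a+\mu\bar a)}\in G_+$. Then $\nu=T(e)$, the vector $e$ is null, and
$$\alpha=T(\mu^{-1}e\,dz+\bar e\,d\bar z)+\Omega'+K(\beta'+\mu\bar\beta')$$
for some forms $\Omega',\beta'$ independent of $\mu$.

This shape is preserved by constant real loops commuting with $\Lambda$, and by $e^{K(a+\mu\bar a)}$ with $a\in\mathbb Ce$. Using these, we arrange that $F|_{\mu=1}=e^{T(\Phi)}e^{K(h)}$ with $h$ normal. By (2.2), $e=\Phi_z$, so $\Phi$ is conformal, and $\Omega'=h\wedge d\Phi$.

The $\mu^{-1}$ terms of $d\alpha+\alpha\wedge\alpha=0$ give $h=H$ and $\beta'(\partial_{\bar z})\in\mathbb C\Phi_z$. Condition (2.6) gives $\beta'(\partial_z)\cdot\Phi_z=0$. By (2.2) and (2.4), $\beta'=\beta$. So $\alpha=\alpha_\mu$, and $\Phi$ is Willmore by Lemma 2.1. ∎

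## 3 The analytic lift

The Lorentzian signature strongly restricts the relative position of $V$ and $\sigma V$.

**Lemma 3.1.** *Let $V=X\mathcal H_+$ with $X\in G$. There are an odd integer $d\ge1$ and an orthogonal loop $F$, holomorphic near $S^1$, such that $V=F\mathcal H_+$ and $\sigma V=F\delta^d\mathcal H_-$. In particular, $V\cap\sigma V$ has basis $Fe_0,\dots,\mu^{d-1}Fe_0$.*

*Proof.* We have $\sigma V=Y\mathcal H_-$ with $Y=X^\sigma\delta$. By the Birkhoff–Grothendieck theorem for the orthogonal group [10], $Y^{-1}X=g_-\mu^{-D}g_+$. Here $g_\pm$ are orthogonal and holomorphic on the two closed hemispheres, and $D\in\mathfrak{so}_N$ is semisimple with integer eigenvalues. With $F=Xg_+^{-1}$, we get $\sigma V=F\mu^D\mathcal H_-$.

For $v,v'\in V\cap\sigma V$, the function $\langle v,v'\rangle$ contains only powers $\mu^j$ with $j\ge0$, and also only powers with $j\le-2$. So it vanishes. The values of $V\cap\sigma V$ at $\mu=1$ therefore form an isotropic subspace stable under conjugation. In signature $(n+1,1)$, such a subspace has dimension at most one. Its dimension is the number of positive eigenvalues of $D$. Hence, after a constant change of basis, $\mu^D=\delta^d$ with $d\ge0$.

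Finally, $Y^{-1}X$ has the same class as $\delta$ in $\pi_1(SO_N)=\mathbb Z/2$, so $d$ is odd. ∎

We use the following facts on the spin representation ([22, Chapter 12], [25]). Let $S$ exchange $e_0$ and $-e_\infty$ and fix $\mathbb C^n$. Put $\kappa v=\mu^{-1}S\bar v$, so that $b(v,\kappa v')$ is the scalar product of $\mathcal H$.

- The Fock space $\mathcal F=\bigwedge\mathcal H_-$ carries an irreducible family of operators $c(v)$, linear and bounded in $v\in\mathcal H$. They satisfy $c(v)c(v')+c(v')c(v)=b(v,v')$ and $c(v)^*=c(\kappa v)$.
- For $X\in G$, the vectors annihilated by $c(X\mathcal H_+)$ form a line, which depends holomorphically on $X$. Its non-zero elements are the *spinors* of $X\mathcal H_+$.
- If $U$ is unitary and $b$-orthogonal, and $[U,\pi_+]$ is Hilbert–Schmidt, then some unitary $\hat U$ satisfies $\hat Uc(v)\hat U^{-1}=c(Uv)$.

Apply the last fact to the involution $U=\kappa\sigma=S\delta^{-1}$. By irreducibility, we can normalise $\hat U^2=1$. Then $(x|y)=(x,\hat Uy)_{\mathcal F}$ is a non-degenerate Hermitian form, and $(c(v)x|y)=(x|c(\sigma v)y)$.

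Define a bounded sesquilinear map $\Theta:\mathcal F\times\mathcal F\to\mathcal H$ by
$$b(\Theta(x,y),v)=(c(v)x|y)\qquad\text{for all }v\in\mathcal H.$$
Then $\sigma\Theta(x,y)=\Theta(y,x)$. If $x$ and $y$ are annihilated by Lagrangians $V_1$ and $V_2$, then
$$\Theta(x,y)\in V_1\cap\sigma V_2 .\tag{3.1}$$

Every $v\in X\mathcal H_+\cap Y\mathcal H_-$ satisfies
$$v=Y\pi_-\left(Y^{-1}X\,\pi_+X^{-1}v\right).\tag{3.2}$$
The right side contains a Hankel operator. It is a bounded map $L^2\to C^0(S^1)$ which depends holomorphically on $X,Y\in G$.

Now let $V(z)$ be a holomorphic family, and $\iota(z)$ a holomorphic choice of spinors. By (3.1) and (3.2), $\Theta(\iota(z),\iota(\bar w))$ is holomorphic in $(z,w)$ with values in $C^0(S^1)$. We set
$$\Psi(z,w)=\Theta(\iota(z),\iota(\bar w))\big|_{\mu=1},\qquad\tau(z)=-\langle\Psi(z,\bar z),e_\infty\rangle .\tag{3.3}$$
The map $\Psi$ is holomorphic and depends continuously on the frames and spinors. By Lemma 3.1, $\Psi(z,\bar z)$ is a real null vector.

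**Lemma 3.2.** *If $d=1$ and $\iota$ is a spinor of $V$, then $\Theta(\iota,\iota)\ne0$.*

*Proof.* The functional $\omega(y)=(y\iota|\iota)$ on the algebra generated by the $c(v)$ is non-zero, by irreducibility. It vanishes on products that end in $c(V)$ or begin in $c(\sigma V)$. We have $\mathcal H=V+\sigma V+\mathbb Cv_0$ with $v_0=\mu^{-1}Fe_\infty$. By reordering products, we see that $\omega$ is determined by $\omega(1)$ and $\omega(c(v_0))$.

The vector $u=Fe_0$ lies in $V\cap\sigma V$, and $b(u,v_0)=-1$. So $\omega(1)=-\omega(c(u)c(v_0)+c(v_0)c(u))=0$. Hence $\omega(c(v_0))\neq0$. ∎

**Proposition 3.3.** *If $V$ is framed by an extended frame $F$ of $\Phi$, then $\tau$ does not vanish, and*
$$\Psi(z,\bar z)=\tau\psi,\qquad\Delta\log|\tau|=|H|^2e^{2\lambda}.\tag{3.4}$$

*Proof.* As $F$ is real, $\sigma V=F\delta\mathcal H_-$. The first two claims follow from (3.1) and Lemma 3.2.

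Fix a point, and put $p=\mu^{-1}Fe_\infty$, $q=\mu^{-1}F\Phi_z$ and $x=c(p)c(q)\iota$. Let $v=Fv_0$ with $v_0\in\mathcal H_+$ constant. By (2.3),
$$\partial_zv\equiv b(q,v)p-b(p,v)q\pmod V.$$
Differentiating $c(v)\iota=0$ therefore gives $c(v)(\partial_z\iota-x)=0$. So $\partial_z\iota=a\iota+x$ for some $a\in\mathbb C$.

The vector $x$ is annihilated by the Lagrangian
$$V_1=\mathbb Cp+\mathbb Cq+\{v\in V:b(v,p)=b(v,q)=0\}.$$
In the frame $F$, the relevant subspaces are spanned by the following powers of $\mu$.

| | $e_0$ | $\Phi_{\bar z}$ | normal | $\Phi_z$ | $e_\infty$ |
|---|---|---|---|---|---|
| $V_1$ | $\ge1$ | $\ge1$ | $\ge0$ | $\ge-1$ | $\ge-1$ |
| $\sigma V$ | $\le0$ | $\le-1$ | $\le-1$ | $\le-1$ | $\le-2$ |
| $\sigma V_1$ | $\le-1$ | $\le0$ | $\le-1$ | $\le-2$ | $\le-1$ |

By (3.1), $\Theta(x,\iota)\in\mathbb Cq$ and $\Theta(x,x)\in\mathbb Cp$.

Now evaluate at $\mu=1$, where $q=\psi_z$ and $p$ is null. From $\partial_z(\tau\psi)=a\tau\psi+\Theta(x,\iota)$ we get $a=\partial_z\log|\tau|$ and $\Theta(x,\iota)=\tau\psi_z$. From $\partial_z\partial_{\bar z}(\tau\psi)=\Theta(a\iota+x,a\iota+x)$ we then get
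$$\Theta(x,x)=\tau\left((\partial_z\partial_{\bar z}\log|\tau|)\,\psi+\psi_{z\bar z}\right).$$
This vector is null. Since $\langle\psi,\psi_{z\bar z}\rangle=-|\Phi_z|^2$ and $\langle\psi_{z\bar z},\psi_{z\bar z}\rangle=|\Phi_z|^4|H|^2$, we obtain $\partial_z\partial_{\bar z}\log|\tau|=\frac12|\Phi_z|^2|H|^2$. This is (3.4). ∎

## 4 Regularity of weak limits

We recall the following estimates for a branched Willmore disc. They follow from the expansions of [1] and the $\varepsilon$-regularity of [23] on dyadic annuli. There is a null vector $A\ne0$ such that
$$\Phi_z=\theta z^{\theta-1}\left(A+O(|z|^{1/2})\right),\qquad|z|^\theta|\mathbb I|_g+|z|^{\theta+1}|\nabla H|=O(|z|^{1/2}).\tag{4.1}$$
The same decay holds for all scale-invariant derivatives of $\mathbb I$. Furthermore,
$$|H|+|z||\nabla H|=O\left(|z|^{-r}\,|\log|z||\right),\qquad H=\mathrm{Re}(Cz^{-r})+O(|z|^{1/2-r})\ \text{ if }r\ge1.\tag{4.2}$$
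In particular, the logarithmic potential $f$ of $|H|^2d\mathrm{vol}$ is continuous.

*Proof of Theorem A.* **Step 1. Convergence.** Normalise the extended frames $F_k$ by (2.7) at a point $z_0\ne0$. They are defined on $\mathbb D$ and converge smoothly on $\mathbb D\setminus\{0\}$. The limit is an extended frame of $\Phi$. In particular, the monodromy of $\Phi$ is trivial.

Holomorphic line bundles on $\mathbb D$ are trivial, so $F_k\mathcal H_+$ has holomorphic spinors $\iota_k$ on $\mathbb D$. By (3.4), $\log|\tau_k|-f_k$ is harmonic. After multiplying $\iota_k$ by a non-vanishing holomorphic function, we have $|\tau_k|=e^{f_k}$.

Near any point of $\mathbb D\setminus\{0\}$, the proof of Lemma 2.3 (1) gives convergent holomorphic frames. These give convergent holomorphic spinors $\iota_k'$, whose functions $\tau_k'$ have a non-vanishing limit. Write $\iota_k=p_k\iota'_k$. Since $f_k\to f+\ell\log|z|^2$ locally uniformly off $0$, the moduli $|p_k|$ converge to a positive function.

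Multiply $\iota_k$ by a unimodular constant so that $\iota_k(z_0)$ converges. By connectedness, $\iota_k$ then converges locally uniformly on $\mathbb D\setminus\{0\}$.

The maps $\Psi_k$ of (3.3) are thus holomorphic on $\mathbb D^2$ and converge uniformly on every torus $|z|=|w|=\rho$ with $0<\rho<1$. By Cauchy's formula, they converge on $\mathbb D^2$. The sign of $\tau_k$ is eventually constant, and we absorb it in $\Psi_k$.

**Step 2. Statements (1) and (2).** The limit
$$|z|^{2\ell}e^f\left(1,\Phi,\tfrac12|\Phi|^2\right)$$
is real-analytic on $\mathbb D$. The leading Taylor term of its first component is $e^{f(0)}|z|^{2\ell}$, so $\ell$ is an integer. This proves (1). If $\ell<1$, then $\ell=0$ and the first component does not vanish. Dividing by it gives (2).

**Step 3. Statement (3).** For $n=3$, the vector $C$ is a multiple of the normal at $0$, so $C\cdot C\ne0$. We may assume $2r>\theta$. Put $j=\theta-r\ge1$. By (4.1) and (4.2), there is $c>0$ such that the function
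$$E=c\left(\frac{|C|^2|z|^{2j}}{j^2}+\frac{\mathrm{Re}\left(C\cdot C\;z^{\theta-2r}\bar z^{\theta}\right)}{\theta(\theta-2r)}\right),$$
homogeneous of degree $2j$, satisfies $\Delta(f-E)=O(|z|^{2j-3/2})$. As the exponent is not an integer, $f=h+E+O(|z|^{2j+1/2})$ with $h$ harmonic near $0$. The function
$$|z|^{2\ell}e^{f-h}=|z|^{2\ell}+|z|^{2\ell}E+O(|z|^{2\ell+2j+1/2})$$
is real-analytic, so $|z|^{2\ell}E$ is a polynomial. This forces $\ell+\theta-2r\ge0$. ∎

## 5 Removability of the puncture

**Theorem 5.1.** *If a branched Willmore disc has trivial monodromy, then its curve $V$ extends holomorphically to $z=0$.*

*Proof.* **Step 1. Asymptotics of the frame.** Let $F_*=\exp T(\mu^{-1}z^\theta A+\bar z^\theta\bar A)$, and write the extended frame as $F=EF_*$. For a loop-valued function $Z$, put $\hat Z=z^{-\theta\Lambda}Zz^{\theta\Lambda}$. This multiplies $T$-components by $z^{-\theta}$ and $K$-components by $z^\theta$. So $\hat F_*$ is bounded, and (4.1) gives
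$$|z|\,\big\|\widehat{E^{-1}dE}\big\|=O(|z|^{1/2}).\tag{5.1}$$

Along $z=e^{-t}$ we therefore have $\hat E'=\theta[\Lambda,\hat E]+\hat E\eta$, with $\eta=O(e^{-t/2})$ in $\mathfrak g$. Let $\mathrm p_j$ be the projection of matrices onto the $j$-eigenspace of $\mathrm{ad}\,\Lambda$. For $t_0$ large, the equation
$$U(t)=I+\sum_{j<0}\int_{t_0}^te^{j\theta(t-t')}\mathrm p_j(U\eta)\,dt'-\sum_{j\ge0}\int_t^\infty e^{j\theta(t-t')}\mathrm p_j(U\eta)\,dt'$$
has a bounded solution, by contraction. It solves the same differential equation as $\hat E$, and it tends to $I$.

This solution is orthogonal. Indeed, let $\dagger$ denote the adjoint for $\langle\,,\rangle$. Then $Q=UU^\dagger$ solves $Q'=\theta[\Lambda,Q]$, tends to $I$, and has no component with $j<0$ at $t_0$. So $Q=I$.

Multiplying $F$ on the left by a constant element of $G$ does not affect the conclusion. We may thus assume $\hat E=U$ on the real axis. By hypothesis $E$ is single-valued. Integrating (5.1) along circles, we get $\hat E\to I$ as $z\to0$.

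**Step 2. A meromorphic frame.** Let $M=e^{\mu^{-1}T(A)}\in G_-$. Then $V=z^{\theta\Lambda}\hat EM\mathcal H_+$. Factor $M^{-1}\hat EM=Y_-g_+$. As in Lemma 2.3 (1), $Y_-$ is holomorphic for $z\ne0$. It tends to $I$, so it is holomorphic at $0$.

Put $Y=MY_-M^{-1}=\sum Y_jz^j$. Then $X=z^{\theta\Lambda}YM$ is a frame of $V$ that contains no positive power of $\mu$. By (2.6), $X^{-1}X'$ is affine in $\mu^{-1}$. Hence
$$\zeta=M(zX^{-1}X')M^{-1}=\theta Y^{-1}\Lambda Y+zY^{-1}Y'$$
is holomorphic at $0$, its Taylor coefficients $\zeta_j$ are polynomials in $\mu^{-1}$, and $\zeta_0=\theta\Lambda$. We have
$$(j+\theta\,\mathrm{ad}\,\Lambda)Y_j=\sum_{i<j}Y_i\zeta_{j-i}.$$
The operator on the left is invertible for $0<j<\theta$. So $Y_1,\dots,Y_{\theta-1}$ are polynomials in $\mu^{-1}$.

**Step 3. Reduction to finite dimension.** Nilpotent elements span $\mathfrak{so}_N$. Arguing order by order in $z$, we find a finite product $P(z)$ of loops $\exp(z^j\mu^{-i}Z)$, with $Z$ nilpotent, such that $YP^{-1}=\exp(z^\theta B(z))$ with $B$ holomorphic and $\mathfrak g$-valued.

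On $\mathfrak{so}_N$ the eigenvalues of $\mathrm{ad}\,\Lambda$ are $0$ and $\pm1$. So $z^{\theta\Lambda}YP^{-1}z^{-\theta\Lambda}$ is a $G$-valued map which is holomorphic at $0$. It remains to extend the curve
$$L(z)=z^{\theta\Lambda}P(z)M\mathcal H_+ .$$

For some $m$ we have $\mu^m\mathcal H_+\subset L(z)\subset\mu^{-m}\mathcal H_+$. Thus $L$ is an algebraic curve in a finite-dimensional Grassmannian, and it extends to $z=0$. The limit is Lagrangian and stable under multiplication by $\mu$.

To frame it, choose a basis of the $\mathbb C[\mu]$-module of Laurent polynomials in $L(0)$. Extend it to holomorphic sections of $L(z)$ of bounded degree in $\mu$. For small $z$, these form a matrix $g$, invertible for $0<|\mu|<3$, with $L=g\mathcal H_+$. Since $L$ is Lagrangian, $Q=g^\dagger g$ is holomorphic and invertible for $|\mu|<3$. Solve $\partial_\mu k=-\frac12Q^{-1}(\partial_\mu Q)k$, with an initial value at $\mu=0$ that is holomorphic in $z$ and satisfies $k^\dagger Qk=I$. Then $gk$ is orthogonal. Up to a constant reflection, it is a holomorphic frame of $L$ in $G$. ∎

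When $V$ extends, $\tau$ is real-analytic near $0$. By (3.4), $\log|\tau|-f$ is harmonic off $0$ and bounded above. Hence
$$|\tau|=|z|^{2\ell_0}e^{f+h},\qquad h\text{ harmonic}.\tag{5.2}$$
As in Step 2 of the proof of Theorem A, $\ell_0$ is a non-negative integer.

**Lemma 5.2.** *If $\gamma=0$ and $2r<\theta$, then the monodromy is trivial and $\ell_0=0$. In particular, $\Phi$ is real-analytic.*

*Proof.* As $\gamma=0$, there is a single-valued $L$ with $dL=*J$. Put $a=\frac12(H+iL)$. By (4.1) and (4.2), $a=O(|z|^{-r}\log^2|z|)$. By (2.3), $\beta-da=\frac12|H|^2\bar\partial\Phi$.

On the universal cover of the punctured disc, consider the real frame $\tilde F=Fe^{-K(a+\mu\bar a)}$ of $V$. By (2.1),
$$\|\tilde F^{-1}d\tilde F\|\lesssim(1+|H|+|a|)^2|\nabla\Phi|=O\left(|z|^{\theta-1-2r}\log^4|z|\right)=O(|z|^{-1/2}).$$
So $\tilde F$ converges along rays, and its variation along small circles tends to $0$. It is therefore single-valued and continuous at $0$.

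Thus $V(0)$ has the real frame $\tilde F(0)$, and $\tilde F(0)e_0=\psi(0)$ at $\mu=1$. Lemma 3.2 gives $\tau(0)\ne0$. ∎

## 6 Desingularisation of branch points

We perturb the extended curve twice. We first remove the zeros of $\nu$, and then translate by a generic complex loop.

A holomorphic map $\nu\not\equiv0$ into $\mathfrak{so}_N$ is *Legendre* if, off its zeros, $\nu=p\wedge q$ with $\Pi=\mathrm{span}(p,q)$ isotropic and $\langle p',q\rangle=0$. The plane $\Pi$ extends holomorphically across the zeros.

For $n=3$ we use the classical isomorphism $\mathfrak{so}_5\cong S^2\mathbb C^4$, where $\mathbb C^4$ carries a symplectic form $\varpi$. The elements $p\wedge q$ above are the squares $s\otimes s$, and the Legendre condition reads $\varpi(s,s')=0$.

**Lemma 6.1.** *A Legendre map $\nu$ is a locally uniform limit of nowhere vanishing Legendre maps in each of the following cases:*

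1. *$n\ge4$, and the domain is a disc or $\mathbb C$;*
2. *$n=3$, the order of $\nu$ at $0$ is even, and the domain is a small enough disc.*

*Proof.* **Case 1.** Lift $\Pi$ to a holomorphic map into $SO_N(\mathbb C)$. Since $N\ge6$, this provides a holomorphic null vector $h\in\Pi^\perp\setminus\Pi$. The map $u\mapsto\langle u',h\rangle$ is a linear form on the bundle $\Pi$. Choose a nowhere vanishing holomorphic section $q$ of $\Pi$ in its kernel, and write $\nu=p\wedge q$ with $p$ a holomorphic section of $\Pi$. Then $(p+\varepsilon h)\wedge q$ is Legendre, and it has no zero for $\varepsilon\ne0$.

**Case 2.** Write $\nu=s\otimes s$, where $s$ vanishes at $0$ to order $k$. We may assume $k\ge1$. Put $\{u,v\}=uv'-u'v$. In suitable symplectic coordinates, the constraint is $\{s_1,s_2\}+\{s_3,s_4\}=0$, the component $s_1$ has order $k$, and the other components have higher order. After applying an element of $SL_2$ to $(s_3,s_4)$, the order $l\in(k,\infty]$ of $s_4$ is different from $2k$.

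We claim that there is a polynomial $h$ with $h(0)=1$ such that $\{h,s_4\}/s_1^2$ has no residue at $0$. If $l>2k$, take $h=1$. If $l<2k$, take $h=1+cz^{2k-l}$. The coefficient of $c$ in the residue is a non-zero multiple of $l-k$, so a suitable $c$ exists.

The function $t=-s_1\int\{h,s_4\}/s_1^2$ is holomorphic, because the integral has a pole of order less than $k$. It satisfies $\{s_1,t\}=-\{h,s_4\}$. So $(s_1,s_2+\varepsilon t,s_3+\varepsilon h,s_4)$ satisfies the constraint. It has no zero on a disc where $s_1$ vanishes only at $0$. ∎

**Lemma 6.2.** *Let $V$ be a Willmore curve on a disc or on $\mathbb C$, with a holomorphic frame. For a dense set of $g\in G$, the curve $gV$ has the following properties: $\tau$ vanishes nowhere, and the map $\Phi$ defined by $\Psi(z,\bar z)=\tau\psi$ satisfies $\Phi_z\ne0$ everywhere.*

*Proof.* Fix an isotropic plane $\Pi_0$. For $X\in G$, let $d(X)$ be the integer of Lemma 3.1. On the open set $\{d=1\}$, let $v$ span $X\mathcal H_+\cap\sigma X\mathcal H_+$, and put $u=(X^{-1}v)|_{\mu=0}$. This is a non-zero null vector. Call $X$ *bad* if $d\ge3$, or if $d=1$ and either $v(1)\in\mathbb Ce_\infty$ or $u\perp\Pi_0$.

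**Step 1.** We show that the bad set is covered by countably many submanifolds of $G$ of finite real codimension at least $3$.

Suppose $d(X)=d\ge3$, and put $V_0=X\mathcal H_+$ and $Y=X^\sigma\delta$. The Fredholm operator $\pi_+\mu^{d-1}Y^{-1}X$ on $\mathcal H_+$ has kernel and cokernel isomorphic to
$$V_0\cap\mu^{1-d}\sigma V_0=\mathbb CFe_0\qquad\text{and}\qquad\mathcal H/(V_0+\mu^{1-d}\sigma V_0).$$
By Lyapunov–Schmidt reduction, nearby loops with the same $d$ lie in the zero set of a smooth map into this cokernel.

Along $e^{itZ}X$ with $Z$ real, $Y$ becomes $e^{-itZ}Y$. So the derivative of that map is the class of $2iZFe_0$. Real elements span $\mathfrak g$ over $\mathbb C$. By density, the complex span of these classes therefore contains those obtained from $Z=\mu^{-1}FT(x)F^{-1}$, namely the classes of $\mu^{-1}Fx$ for $x\in\mathbb C^n$. As $d\ge3$, they span a space of dimension $n$. The derivative thus has real rank at least $n\ge3$. Since $G$ is separable, this settles the case $d\ge3$.

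On $\{d=1\}$, the map $X\mapsto[v(1)]\in S^n$ is equivariant under left multiplication by real loops. By (2.7), it is a submersion. So the condition $v(1)\in\mathbb Ce_\infty$ has codimension $n$.

Likewise, $X\mapsto[u]$ is equivariant under right multiplication by constants, so it is a submersion onto the complex quadric. The condition $u\perp\Pi_0$ defines a subvariety of the quadric of complex codimension $2$.

**Step 2.** Choose a smooth frame $X(z)$ of $V$ for which $\Pi\equiv\Pi_0$. The map $(g,z)\mapsto gX(z)$ is a submersion. The preimage of each submanifold of Step 1 projects to $G$ by a Fredholm map of negative index. By the Sard–Smale theorem [26], for a dense set of $g$ no loop $gX(z)$ is bad. For such $g$, Lemma 3.2 shows that $\tau$ has no zero.

**Step 3.** Replace $V$ by $gV$, and let $v=\Theta(\iota,\iota)$. Since $\sigma V$ is antiholomorphic, $\partial_zv\in\mu^{-1}V\cap\sigma V$. At a given point, in the frame of Lemma 3.1, this means
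$$\partial_zv=F\left(ae_0+\mu^{-1}(a'e_0+e)\right),\qquad a,a'\in\mathbb C,\quad e\in\mathbb C^n.$$
By (2.6), $a'e_0+e$ represents $\nu u$, while $e_0$ represents a multiple of $u$. We have $\nu u\ne0$ because $u\not\perp\Pi_0$. As $\nu^2=0$, the vector $\nu u$ is not proportional to $u$. So $e\ne0$. Evaluating at $\mu=1$ gives $\Phi_z\ne0$. ∎

**Proposition 6.3.** *Let $\Phi$ be a branched Willmore immersion of a disc or of $\mathbb C$, with trivial monodromy. Suppose that its extended curve has a holomorphic frame $X$ with*
$$X^{-1}X'=\mu^{-1}\nu+\xi,\qquad\xi\in\mu\mathfrak g_+,$$
*and that Lemma 6.1 applies to $\nu$. Then $\Phi$ is a limit of conformal Willmore immersions of the same domain. The convergence is smooth off the branch points, and the energy lost at each branch point is $4\pi\ell_0$, with $\ell_0$ as in (5.2).*

*Proof.* The map $\nu$ is Legendre by (2.6). Take $\nu_k\to\nu$ from Lemma 6.1. Solve $X_k^{-1}X_k'=\mu^{-1}\nu_k+\xi$ with $X_k(0)\to X(0)$. Each $V_k=X_k\mathcal H_+$ is a Willmore curve. By Lemma 6.2, we can choose the initial values so that $V_k$ defines a real-analytic map $\Phi_k$ into $\mathbb R^n$ with $\partial_z\Phi_k\ne0$.

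Since $X_k\to X$, suitable local spinors give $\Psi_k\to\Psi$. Hence $\Phi_k\to\Phi$ smoothly off the branch points.

Near a fixed regular point of $\Phi$, the curve $V_k$ has a smooth real frame for large $k$, by (2.5). Lemma 2.3 (2) and Proposition 3.3 show that, near this point, $\Phi_k$ is conformal and Willmore and satisfies (3.4). By analytic continuation, all three properties hold everywhere. In particular, $\Phi_k$ is an immersion.

On a small disc $B$ around a branch point, (3.4) and (5.2) give
$$\int_B|H_k|^2d\mathrm{vol}_k=\int_{\partial B}*\,d\log|\tau_k|\ \longrightarrow\ \int_{\partial B}*\,d\log|\tau|=\int_B|H|^2d\mathrm{vol}+4\pi\ell_0 .\qquad∎$$

*Proof of Theorem B.* We saw in Section 4 that a weak limit has trivial monodromy. For $n=3$, the cone of non-zero null vectors has fundamental group $\mathbb Z/2$. On a small circle, $\partial_z\Phi_k$ is null-homotopic in this cone. By (4.1), $\Phi_z$ has class $\theta-1$. So $\theta$ is odd.

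Conversely, assume the two conditions. By Theorem 5.1 and factorisation near $I$, the curve $V$ has a holomorphic frame $X=X(0)X_-$ near $0$, with $X_-\in G_-$. Then $X^{-1}X'=\mu^{-1}\nu$. For $n\ge4$, Proposition 6.3 concludes the proof.

For $n=3$ we must check that $\nu$ has even order at $0$. On a small circle, write $X=Fg$ with $g\in G_+$, so that $\nu=g_0^{-1}T(\Phi_z)g_0$ with $g_0=g|_{\mu=0}$. The loop $z\mapsto g_0$ in $SO_5(\mathbb C)$ is homotopic to
$$g|_{\mu=1}=e^{-K(H)}e^{-T(\Phi)}X|_{\mu=1},$$
which is contractible. Hence $\nu$ and $T(\Phi_z)$ have the same class in the fundamental group $\mathbb Z/2$ of $(\mathbb C^4\setminus\{0\})/\pm1$. The order of $\nu$ therefore has the parity of $\theta-1$. ∎

Statement (1) of Theorem C follows from Lemma 5.2 and the same argument. Statement (2) follows from (1), Theorem B and Theorem A (3), since Stokes' theorem gives $\gamma=0$ for every weak limit. Statement (3) is proved at the end of the next section.

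## 7 Classification of bubbles

*Proof of Theorem D (1) and (2).* A bubble has trivial monodromy, since the approximating connections are flat on discs. By Theorem 5.1, $V$ extends to $\mathbb{CP}^1$. The local quotients of the components of $\Psi$ define a meromorphic map on $\mathbb{CP}^1\times\mathbb{CP}^1$. Such a map is rational.

The function $|\tau|$ is a Hermitian metric on the line bundle of spinors, with zeros described by (5.2). If this bundle has degree $-m$, integrating (3.4) gives
$$W(\Phi)=4\pi\Big(m-\sum\ell_0\Big),$$
where the sum runs over the branch points. This proves (1).

Conversely, let $n\ge4$, and assume that the monodromy is trivial. By [5], a topologically trivial holomorphic principal bundle over a Stein manifold, with Banach Lie structure group, is holomorphically trivial. So $V$ has a holomorphic frame on $\mathbb C$. A change of frame independent of $\mu$ makes $\xi|_{\mu=0}=0$.

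Proposition 6.3 now gives Willmore immersions of $\mathbb C$ converging to $\Phi$ off the branch points. On each fixed disc, their limiting energy is at most $4\pi m$. It suffices to let $R_k\to\infty$ slowly. ∎

For $n=3$, identify $\mathbb C^3$ with the symmetric $2\times2$ matrices, with quadratic form $-\det$. The map $\Gamma\mapsto[1:\Gamma:\det\Gamma]$ embeds it in the quadric $Q^3$. The group $Sp_4(\mathbb C)$ acts transitively on $Q^3$, by $\Gamma\mapsto(a\Gamma+b)(c\Gamma+d)^{-1}$. It preserves the curves with $\Gamma'=ss^t$ and $s$ meromorphic, replacing $s$ by $(c\Gamma+d)^{-t}s$. We use two further facts.

- A general translate of a curve in $Q^3$ is transverse to the strata of the divisor at infinity (Kleiman [12]). So it has only simple poles.
- If a null curve $\Gamma$ has only simple poles and $\Gamma'\ne0$, then an inversion of $\mathrm{Re}\,\Gamma$ centred off the image is a smooth Willmore immersion. On $\mathbb{CP}^1$, its energy is $4\pi$ times the number of poles (Bryant [3]).

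*Proof of Theorem D (3).* **Step 1. Necessity.** Bryant's quartic form [3] is holomorphic for the approximating immersions. By the maximum principle, the quartic form of the bubble is holomorphic on $\mathbb C$. This form is scale-invariant and vanishes on planes, so (4.1) shows that its coefficient is $o(|z|^{-4})$ at infinity. It therefore vanishes.

By Bryant's argument [3] (see also [14]), which is local, a Möbius image of $\Phi$ is then minimal. This image is harmonic, and rational by (1). So it equals $\mathrm{Re}\,\Gamma$ for a rational null curve $\Gamma$.

As in the proof of Theorem B, $\Phi_z$ is null-homotopic in the null cone along every circle that avoids the exceptional set. So all multiplicities are odd. This includes the one at $\infty$, because the change of variable $z\mapsto1/z$ multiplies $\Phi_z$ by $-z^2$.

**Step 2. Sufficiency.** Since the multiplicities are odd, $\Gamma'=ss^t$ with $s=(u,v)$ rational. It suffices to approximate $\Gamma$, off a finite set, by null immersions $\mathbb{CP}^1\to Q^3$ of bounded degree. Indeed, the two facts above turn small general translates of these into Willmore spheres of bounded energy that converge to $\Phi$.

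This approximation problem is invariant under $Sp_4(\mathbb C)$. So we may assume that $\Gamma$ has only simple poles $p_1,\dots,p_m$ and that $v\not\equiv0$. Choose the coordinate so that $\Gamma$ is regular at $\infty$ and $v\sim c/z$ there, with $c\ne0$.

Let $h=\prod(z-p_i)$, and replace $u$ by $u+\varepsilon h$. The products $uh$, $vh$ and $h^2$ are polynomials, so no residue is created. We obtain rational null curves $\Gamma_\varepsilon$ of bounded degree, which converge to $\Gamma$ on $\mathbb C\setminus\{p_1,\dots,p_m\}$.

For small $\varepsilon\ne0$, these curves are immersed in $Q^3$:

- At each $p_i$, the pole is still simple.
- Elsewhere in $\mathbb C$, the function $u+\varepsilon h$ does not vanish at the finitely many zeros of $v$.
- At $\infty$, translate so that $\int v^2\to0$. The entries $\int(u+\varepsilon h)^2$, $\int(u+\varepsilon h)v$ and $\int v^2$ are asymptotic to $\frac{\varepsilon^2z^{2m+1}}{2m+1}$, $\frac{\varepsilon cz^m}m$ and $-\frac{c^2}z$. Hence
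$$\det\Gamma_\varepsilon\sim-\varepsilon^2c^2\Big(\frac1{2m+1}+\frac1{m^2}\Big)z^{2m}.$$
The quotient of $\det\Gamma_\varepsilon$ by the first entry is an affine coordinate on $Q^3$, and it has a simple zero at $\infty$. ∎

*Proof of Theorem C (3).* Let $s=(z^{-(\theta+1)/2},z^{(\theta-1)/2-r})$, and let $\Gamma$ be the primitive of $ss^t$ with monomial entries. Put $x=\mathrm{Re}\,\Gamma$ and $\Phi=x/|x|^2$ on a small disc. Then $\Phi$ has multiplicity $\theta$. We have $|H|=2|x^\perp|$, and $x^\perp$ has a non-zero leading term of order $|z|^{-r}$ because $r\ne\theta$. So the second residue is $r$.

We compute
$$\det\Gamma=\frac{(\theta-r)^2}{\theta r^2(2r-\theta)}\,z^{-2r}.$$
Hence $\Gamma^*=-\Gamma^{-1}$ is a polynomial null curve. Its spinor $s^*$ has monomial entries of degrees $(\theta-1)/2$ and $(2r-\theta-1)/2$.

Add $\varepsilon$ to the first entry of $s^*$, integrate, and add a small general constant. This gives immersed null curves $\Gamma^*_\varepsilon\to\Gamma^*$ for which $p_\varepsilon=\det\Gamma_\varepsilon^*$ has only simple zeros. Let $x_\varepsilon$ be a small translate of $-\mathrm{Re}\,(\Gamma_\varepsilon^*)^{-1}$ that avoids the origin. Then $\Phi_\varepsilon=x_\varepsilon/|x_\varepsilon|^2$ are Willmore immersions that converge to $\Phi$ off $0$.

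The function $|p_\varepsilon|^2|x_\varepsilon|^2$ is smooth and positive. Since $x_\varepsilon$ is minimal, the Laplacian of its logarithm is the energy density of $\Phi_\varepsilon$. Off $0$, it converges to a multiple of $|z|^{4r}|x|^2$, which is comparable to $|z|^{2(2r-\theta)}$. The boundary integral in the proof of Proposition 6.3 gives $\ell=2r-\theta$. ∎
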